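# Grossberg's amalgamation conjecture is equivalent to a proper class of measurable cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grossberg conjectured that the amalgamation property for abstract elementary classes has a Hanf number. We prove that such a number exists for Löwenheim–Skolem number $\lambda$ if and only if there is a measurable cardinal above $\lambda$. The conjecture is therefore equivalent to the existence of a proper class of measurable cardinals, and it is false in $L$. The main step is a ZFC theorem that codes any second-order spectrum, below the first measurable, into the amalgamation spectrum of a universal $L_{\omega_1,\omega}$-sentence.

## 1. Introduction

Throughout, $\lambda,\mu,\nu,\kappa,\rho$ are infinite cardinals. For an abstract elementary class (AEC) $(\mathbf K,\prec)$ we use the usual convention that the vocabulary has size at most $\mathrm{LS}(\mathbf K)$.

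The class has *amalgamation (AP) in $\mu$* if, whenever $M_0\prec M_1,M_2$ all have size $\mu$, there are $\mathbf K$-embeddings of $M_1$ and $M_2$ into a common model that agree on $M_0$. It has *disjoint amalgamation (DAP) in $\mu$* if the two images can always be made to meet only in the image of $M_0$.

**Conjecture** (Grossberg [8, Conjecture 9.3]). For every $\lambda$ there is a $\mu$ such that every AEC with $\mathrm{LS}(\mathbf K)\le\lambda$ that has AP in $\mu$ has AP in all cardinals $\ge\mu$.

Let $H(\lambda)$ be the least such $\mu$, if there is one. A variant is used in [1, 6]: let $H'(\lambda)$ be the least uncountable $\mu$ such that, for these classes, AP in cofinally many cardinals below $\mu$ implies AP in all cardinals $\ge\mu$.

Write $\mathsf m(\lambda)$ and $\mathsf{sc}(\lambda)$ for the least measurable and the least strongly compact cardinal above $\lambda$. The value is $\infty$ if there is none.

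### Previous results

To my knowledge, the best known bounds were
$$\beth_{\lambda^+}\ \le\ H(\lambda),\,H'(\lambda)\ \le\ \mathsf{sc}(\lambda).$$

The lower bound is due to Kolesnikov and Lambie-Hanson [9], following Baldwin, Kolesnikov and Shelah [2]. They also showed that $\beth_{\lambda^+}$ is the exact Hanf number for coloring classes. The upper bound comes from the ultraproduct argument of Baldwin and Boney [1], who asked whether it is optimal. It was not known whether the conjecture needs any large cardinals.

The first measurable had been reached for two other properties: maximal models, by Baldwin and Shelah [3], and joint embedding, by Boney and Souldatos [6]. The class in [6] fails AP in all sufficiently large cardinals, so it does not bear on the conjecture. That paper leaves open whether AP cofinally below the first measurable implies AP eventually below it.

### New results

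**Theorem A.** For every $\lambda$ the following are equivalent.

1. There is a measurable cardinal above $\lambda$.
2. $H(\lambda)$ exists.
3. $H'(\lambda)$ exists.
4. Every AEC with $\mathrm{LS}(\mathbf K)\le\lambda$ either has AP in all sufficiently large cardinals or fails AP in all sufficiently large cardinals.

Hence Grossberg's conjecture holds if and only if there is a proper class of measurable cardinals.

**Theorem B.** Suppose $\mathsf m(\lambda)<\infty$.

1. $H(\lambda)$ and $H'(\lambda)$ are at least $\mathsf m(\lambda)$.
2. The Hanf number for *failure* of amalgamation is exactly $\mathsf m(\lambda)$. That is, $\mathsf m(\lambda)$ is the least $\mu$ such that every AEC with $\mathrm{LS}(\mathbf K)\le\lambda$ that fails AP in some cardinal $\ge\mu$ fails AP in arbitrarily large cardinals.
3. If $\mathsf m(\lambda)=\mathsf{sc}(\lambda)$, then $H(\lambda)=H'(\lambda)=\mathsf{sc}(\lambda)$. Otherwise both numbers are strictly below $\mathsf{sc}(\lambda)$.

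Part 3 determines exactly when the Baldwin–Boney bound is attained. By Magidor [10], the first strongly compact cardinal can consistently equal the first measurable, and can consistently exceed it.

Both theorems rest on a ZFC construction. By a *$\lambda$-universal class* we mean the class of models of a sentence
$$\bigwedge_{n\ge1}\forall x_1\dots x_n\,\psi_n(x_1,\dots,x_n),$$
ordered by substructure. Here each $\psi_n$ is a quantifier-free $L_{\lambda^+,\omega}$-formula, and the vocabulary consists of $\lambda$ symbols, all of positive arity. Such a class is an AEC with Löwenheim–Skolem number $\lambda$. For convenience we admit the empty structure.

For a sentence $\varphi$ of full second-order logic with one unary predicate $\Lambda$, put
$$S_\lambda(\varphi)=\{\,|A| : (A,\Lambda)\models\varphi\text{ for some }\Lambda\subseteq A\text{ with }|\Lambda|=\lambda\,\}.$$

**Theorem C.** For every $\lambda$ and $\varphi$ there is a $\lambda$-universal class $\mathbf K_\varphi$ that fails AP exactly in the cardinals
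$$\{\,2^\kappa:\kappa\in S_\lambda(\varphi),\ \kappa<\mathsf m(\lambda)\,\}$$
and has DAP in all other infinite cardinals. It has models of every size, joint embedding, and no maximal models.

For example, in ZFC there is a universal $L_{\omega_1,\omega}$-sentence that fails AP in $\beth_{\omega_1+1}$ and nowhere else. Likewise, let $\varphi$ say that $|A|$ is a $\beth$-fixed point greater than $|\Lambda|$. Then $\mathbf K_\varphi$ has AP in every infinite cardinal up to and including $\beth_{(2^\lambda)^+}$, and fails it later.

### Method

The starting point is the bounded symbiosis of Galeotti, Khomskii and Väänänen [7]. They surround a structure with a piece of the set-theoretic universe that is correct about power sets, has Skolem functions, and has size bounded in terms of the structure. An upward transfer principle then produces large cardinals [7, Example 4.4, Theorems 6.3 and 7.5].

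We use the same kind of structure, and the size bound is what confines each failure of AP to a single cardinal. Full power set structures are also used in [3, 6].

In [7] the logic itself enforces correctness about power sets. An AEC cannot do that, so we make failure of amalgamation detect correctness. Section 2 turns a covering property of structures into failure of amalgamation, while ensuring that all other amalgamation problems are solvable. Section 3 shows that a suitable covering property holds exactly when the power set is correct and the underlying set carries no measure. Section 4 contains the easier transfer arguments, and Section 5 proves Theorems A and B.

## 2. From coverings to amalgamation

Fix $\lambda$, and let $I$ be the set of nonempty finite subsets of $\lambda$. Let $\tau$ be a vocabulary that contains an $n$-ary relation symbol $B_{\bar u}$ for every $n\ge1$ and every $\bar u\in I^n$.

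**Definition.** Let $N$ be a $\tau$-structure.

- A *box* of $N$ is a pair $(\bar x,\bar u)$ with $N\models B_{\bar u}(\bar x)$.
- A function $G:N\to I$ *lies in* this box if $G(x_j)\subseteq u_j$ for all $j$.
- $N$ is *covered* if every $G:N\to I$ lies in some box of $N$.

The empty structure has no boxes, so it is not covered.

**Proposition 2.1.** Let $\mathbf C$ be a $\lambda$-universal class of $\tau$-structures. There is a $\lambda$-universal class $\mathbf K$, with models of every size, joint embedding and no maximal models, such that for every $\mu$:

- if $\mathbf C$ has a covered member of size $\mu$, then $\mathbf K$ fails AP in $\mu$;
- otherwise $\mathbf K$ has DAP in $\mu$.

No amalgamation is assumed of $\mathbf C$.

### The class $\mathbf K$

Let $\bigwedge_n\forall\bar x\,\psi_n$ axiomatize $\mathbf C$. Add to $\tau$:

- a unary predicate $P$;
- ternary relations $E_u$, for $u\in I$;
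- $2n$-ary relations $R_{\bar u}$, for $n\ge 1$ and $\bar u\in I^n$;
- $n$-ary functions $w_n$, for $n\ge1$.

Write $Q$ for the complement of $P$, and call its elements *flags*. Write $a\sim_{x,u}b$ for $E_u(x,a,b)$. The axioms of $\mathbf K$ are as follows.

**(K0)** $P$ is closed under the functions of $\tau$. We regard $P$ as a $\tau$-structure.

**(K1)** $E_u\subseteq P\times Q\times Q$. For each $x\in P$:

- each $\sim_{x,u}$ is an equivalence relation on $Q$;
- if $u\subseteq v$ and $a\sim_{x,u}b$, then $a\sim_{x,v}b$;
- for all $a,b\in Q$ there is $u\in I$ with $a\sim_{x,u}b$.

**(K2)** If $R_{\bar u}(\bar x,\bar a)$ holds, then $(\bar x,\bar u)$ is a box of $P$ and $\bar a\in Q^n$. If in addition $a_j\sim_{x_j,u_j}b_j$ for all $j$, then $R_{\bar u}(\bar x,\bar b)$ holds.

**(K3)** For $\bar x\in P^n$, either $\psi_n(\bar x)$ holds or $w_n(\bar x)\in Q$.

These are $\lambda$ many universal sentences of $L_{\lambda^+,\omega}$, so $\mathbf K$ is $\lambda$-universal. Taking $P=\emptyset$ gives models of every size.

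If a model has no flags, then its $P$-part belongs to $\mathbf C$, by (K3). Conversely, every $N\in\mathbf C$ expands to a model without flags: make all $E_u$ and $R_{\bar u}$ empty, and let $w_n$ be the first projection. In a model with flags, the $P$-part need not belong to $\mathbf C$.

A model without flags can be extended by a single flag $a$. Put $a\sim_{x,u}a$ for all $x\in P$ and $u\in I$, leave the $\tau$-relations unchanged, and let all functions return their first argument on new tuples. For each box $(\bar x,\bar u)$, the truth value of $R_{\bar u}(\bar x,a,\dots,a)$ may be chosen freely.

**Lemma 2.2.** Suppose $M_0\in\mathbf K$ has no flags and its $P$-part $N$ is covered. Then $M_0$ has two one-point extensions in $\mathbf K$ that cannot be amalgamated over $M_0$.

*Proof.* Form $M_1$ by adding a flag $a$ with $R_{\bar u}(\bar x,a,\dots,a)$ true for every box. Form $M_2$ by adding a flag $b$ with $R_{\bar u}(\bar x,b,\dots,b)$ false for every box.

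Suppose both embed over $M_0$ into some $M\in\mathbf K$. Let $a',b'$ be the images of $a,b$, which may be equal. By (K1), for each $x\in N$ choose $G(x)\in I$ with $a'\sim_{x,G(x)}b'$.

Since $N$ is covered, $G$ lies in a box $(\bar x,\bar u)$ of $N$. Then $a'\sim_{x_j,u_j}b'$ for all $j$. But $R_{\bar u}(\bar x,a',\dots,a')$ is true and $R_{\bar u}(\bar x,b',\dots,b')$ is false. This contradicts (K2). ∎

This is the only obstruction to amalgamation.

**Lemma 2.3.** Let $M_0\subseteq M_1,M_2$ be in $\mathbf K$, with $M_1\cap M_2=M_0$. Suppose that $M_0$ has a flag or that its $P$-part is not covered. Then some $M\in\mathbf K$ has both $M_1$ and $M_2$ as substructures.

*Proof.* Write $P_i$, $Q_i$, $\sim^i$ and $R^i$ for the interpretations in $M_i$. By adding new flags if necessary, assume that $Q_1$ and $Q_2$ are nonempty. The universe of $M$ will be $M_1\cup M_2$, with $P=P_1\cup P_2$ and $Q=Q_1\cup Q_2$.

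**Step 1: the symbols of $\tau$ and the $w_n$.** Interpret each relation of $\tau$ as the union of its interpretations in $M_1$ and $M_2$. On tuples contained in $M_1$ or in $M_2$, all functions keep their values. On every other tuple, let the functions of $\tau$ return their first argument, and let $w_n$ return a fixed flag.

Then (K0) holds. So does (K3): for a tuple from some $P_i$ it is inherited, because $\psi_n$ is quantifier-free, and on any other tuple from $P$ the value of $w_n$ is a flag.

**Step 2: the equivalence relations.** For each $x\in P$ we define relations $\sim_{x,u}$ on $Q$ that satisfy (K1) and the following two conditions.

**(a)** If $i\in\{1,2\}$ and $x\in P_i$, then $\sim_{x,u}$ restricts to $\sim^i_{x,u}$ on $Q_i$.

**(b)** Suppose $(\bar x,\bar u)$ is a box of $P_0$, $\bar a\in Q_1^n$, $\bar b\in Q_2^n$, and $a_j\sim_{x_j,u_j}b_j$ for all $j$. Then there is $\bar c\in Q_0^n$ with $a_j\sim_{x_j,u_j}c_j$ for all $j$.

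For $i=1,2$, fix a map $r_i:Q\to Q_i$ that is the identity on $Q_i$. For $x\in P_i\setminus P_0$, put
$$a\sim_{x,u}b\iff r_i(a)\sim^i_{x,u}r_i(b).$$
This satisfies (K1) and (a), and (b) does not concern such $x$. For $x\in P_0$ there are two cases.

*Case 1: $Q_0\neq\emptyset$.* Let $\sim_{x,u}$ be the equivalence relation generated by $\sim^1_{x,u}$ and $\sim^2_{x,u}$. These two relations agree on $Q_0=Q_1\cap Q_2$. So the classes of $\sim_{x,u}$ are:

- the $\sim^i_{x,u}$-classes that are disjoint from $Q_0$, for $i=1,2$;
- for $c\in Q_0$, the union of the $\sim^1_{x,u}$-class and the $\sim^2_{x,u}$-class of $c$.

This gives (a). It also shows that a class meeting both $Q_1$ and $Q_2$ meets $Q_0$. Applying this in each coordinate gives (b).

The relations increase with $u$. Given $a\in Q_1$ and $b\in Q_2$, pick $c\in Q_0$ and $u,v\in I$ with $a\sim^1_{x,u}c$ and $c\sim^2_{x,v}b$. Then $a\sim_{x,u\cup v}b$. So (K1) holds.

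*Case 2: $Q_0=\emptyset$.* Now $Q_1$ and $Q_2$ are disjoint. By hypothesis, some $G:P_0\to I$ lies in no box of $P_0$. Fix $q_1\in Q_1$ and $q_2\in Q_2$. Let $\sim_{x,u}$ be the disjoint union of $\sim^1_{x,u}$ and $\sim^2_{x,u}$, except that the classes of $q_1$ and $q_2$ are merged when $G(x)\subseteq u$.

Condition (a) holds, and the relations increase with $u$. If $a\sim^1_{x,u}q_1$ and $q_2\sim^2_{x,v}b$, then $a\sim_{x,u\cup v\cup G(x)}b$. So (K1) holds.

If $(\bar x,\bar u)$ is a box of $P_0$, then $G(x_j)\not\subseteq u_j$ for some $j$. For that $j$, no $\sim_{x_j,u_j}$-class meets both $Q_1$ and $Q_2$. So (b) holds vacuously.

**Step 3: the relations $R_{\bar u}$.** For $\bar x\in P^n$ and $\bar a\in Q^n$, declare $R_{\bar u}(\bar x,\bar a)$ true exactly when there are $i\in\{1,2\}$ and $\bar b\in Q_i^n$ such that
$$\bar x\in P_i^n,\qquad R^i_{\bar u}(\bar x,\bar b),\qquad a_j\sim_{x_j,u_j}b_j\ \text{ for all } j.$$
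Then (K2) holds, and $R_{\bar u}$ contains $R^1_{\bar u}$ and $R^2_{\bar u}$.

It remains to check that no new instances have been added inside $M_1$ or $M_2$. By symmetry, consider $\bar x\in P_1^n$ and $\bar a\in Q_1^n$ such that $R_{\bar u}(\bar x,\bar a)$ holds, witnessed by $i$ and $\bar b$.

If $i=1$, then (a) and axiom (K2) in $M_1$ give $R^1_{\bar u}(\bar x,\bar a)$.

If $i=2$, then $\bar x\in P_0^n$ and $(\bar x,\bar u)$ is a box of $P_0$. Take $\bar c\in Q_0^n$ as in (b). By (a) and (K2) in $M_2$, we have $R^2_{\bar u}(\bar x,\bar c)$. This tuple lies in $M_0$, so $R^1_{\bar u}(\bar x,\bar c)$ holds too. By (a) and (K2) in $M_1$, we obtain $R^1_{\bar u}(\bar x,\bar a)$.

Thus $M\in\mathbf K$, and $M_1$ and $M_2$ are substructures of $M$. ∎

*Proof of Proposition 2.1.* A covered member of $\mathbf C$ of size $\mu$ expands to a model without flags, so AP fails in $\mu$ by Lemma 2.2.

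Suppose $\mathbf C$ has no such member. A model of size $\mu$ either has a flag, or its $P$-part is a member of $\mathbf C$ of size $\mu$ and hence is not covered. In both cases Lemma 2.3 applies, so DAP holds in $\mu$.

Finally, Lemma 2.3 with $M_0$ empty shows that any two models embed disjointly into a third. This gives joint embedding and shows that no model is maximal. ∎

## 3. Coverings detect the true power set

Fix $\lambda$ and a second-order sentence $\varphi$ in the vocabulary $\{\Lambda\}$. We may assume that its second-order variables are relation variables.

### Structures with a partial power set

Take unary predicates $A$, $F$, $\Lambda$ and $\Lambda_\xi$ for $\xi<\lambda$, and binary function symbols $\mathrm{ev}$ and $\langle\cdot,\cdot\rangle$. Let $T_0$ be the following first-order theory.

1. $A$ and $F$ partition the universe, $\Lambda\subseteq A$, and the $\Lambda_\xi$ are pairwise disjoint singletons contained in $\Lambda$.
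2. $\mathrm{ev}$ maps $F\times A$ into $\Lambda$, and distinct $f\in F$ give distinct functions $\mathrm{ev}(f,\cdot):A\to\Lambda$.
3. $\langle\cdot,\cdot\rangle$ maps $A\times A$ injectively into $A$, and $F\times F$ injectively into $F$.
4. The first-order translation $\varphi^*$ of $\varphi$ holds.

To form $\varphi^*$, relativize the individual quantifiers to $A$, and replace each relation variable $X$ by a variable $f_X$ ranging over $F$. Replace $X(y_1,\dots,y_n)$ by $\Lambda_1(\mathrm{ev}(f_X,\langle y_1,\dots,y_n\rangle))$, where tuples are coded by iterated pairing.

Let $\Omega$ be the sentence
$$\forall x\,\Big(\Lambda(x)\to\bigvee_{\xi<\lambda}\Lambda_\xi(x)\Big).$$

In a model $N$ of $T_0+\Omega$ we identify $\Lambda$ with $\lambda$, and $F$ with a set of functions $A\to\lambda$. Call $N$ *full* if $F$ contains all such functions.

When $F$ contains all functions, every relation on $A$ has a code, so $\varphi^*$ is equivalent to $(A,\Lambda)\models\varphi$. Hence the possible values of $|A|$ in full models of $T_0+\Omega$ are exactly the members of $S_\lambda(\varphi)$. Since $|A|\ge\lambda$, a full model has size $\lambda^{|A|}=2^{|A|}$.

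Call a partial function $s$ from $N$ to $\lambda$ *admissible* if it satisfies the following two conditions.

**(S1)** If $f,h_1,\dots,h_n\in F$ and all $\langle f,h_j\rangle$ are in $\operatorname{dom}s$, then there is $a\in A$ with $h_j(a)=s(\langle f,h_j\rangle)$ for all $j$.

**(S2)** Suppose $f,h\in F$, $a\in A$, and $h$ is the characteristic function of $\{a\}$. If $a$ and $\langle f,h\rangle$ are in $\operatorname{dom}s$ and $s(\langle f,h\rangle)=1$, then $s(a)\neq f(a)$.

Informally, $s{\restriction}A$ claims to be a function missing from $F$. For each $f$, the map $h\mapsto s(\langle f,h\rangle)$ claims to be evaluation at a point where $f$ differs from $s{\restriction}A$. Note that $s$ is admissible if and only if all its finite restrictions are.

**Lemma 3.1.** A model $N$ of $T_0+\Omega$ has no total admissible function if and only if $N$ is full and $|A|<\mathsf m(\lambda)$.

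*Proof.* We use the standard fact that $A$ carries a nonprincipal $\lambda^+$-complete ultrafilter if and only if $|A|\ge\mathsf m(\lambda)$.

Suppose $N$ is not full, and let $g:A\to\lambda$ lie outside $F$. For each $f\in F$ choose $a_f\in A$ with $f(a_f)\ne g(a_f)$. Put
$$s(a)=g(a)\quad(a\in A),\qquad s(\langle f,h\rangle)=h(a_f)\quad(f,h\in F),$$
and let $s$ be $0$ elsewhere. This is well defined by axiom 3. The point $a_f$ witnesses (S1). The hypothesis of (S2) forces $a=a_f$, and then $s(a)=g(a_f)\ne f(a)$. So $s$ is admissible.

Suppose next that $U$ is a nonprincipal $\lambda^+$-complete ultrafilter on $A$. Each $h\in F$ is constant on a set in $U$. Let $s(\langle f,h\rangle)$ be that constant value, and let $s$ be $0$ elsewhere. Condition (S1) holds because finite intersections of members of $U$ are nonempty. Condition (S2) holds vacuously because $U$ is nonprincipal.

Conversely, suppose $N$ is full and $s$ is total and admissible. By fullness, $f=s{\restriction}A$ belongs to $F$. By (S1), the sets
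$$Z_h=\{a\in A:h(a)=s(\langle f,h\rangle)\}\qquad(h\in F)$$
have the finite intersection property. Let $U$ be an ultrafilter on $A$ containing them all. By fullness, every function $A\to\lambda$ is constant on a set in $U$. Hence $U$ is $\lambda^+$-complete.

Suppose $U$ is principal at $a$, and let $h\in F$ be the characteristic function of $\{a\}$. Then $a\in Z_h$, so $s(\langle f,h\rangle)=1$. Now (S2) gives $s(a)\ne f(a)$, contrary to the definition of $f$. So $U$ is nonprincipal, and $|A|\ge\mathsf m(\lambda)$. ∎

### The boxes

For $\bar\xi\in\lambda^n$ there is a first-order formula $\theta_{\bar\xi}(\bar x)$ which says, in models of $T_0+\Omega$, that $x_j\mapsto\xi_j$ is a well-defined admissible partial function. It is the conjunction of the following finitely many formulas.

- For $i,j$ with $\xi_i\ne\xi_j$: the formula $x_i\ne x_j$.
- For nonempty $J\subseteq\{1,\dots,n\}$: "for all $f\in F$ and $h_j\in F$ $(j\in J)$, if $x_j=\langle f,h_j\rangle$ for all $j\in J$, then some $a\in A$ satisfies $\Lambda_{\xi_j}(\mathrm{ev}(h_j,a))$ for all $j\in J$".
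- For $i,j$ with $\xi_j=1$: "for all $f,h\in F$, if $x_i\in A$, $x_j=\langle f,h\rangle$, and $h$ is the characteristic function of $\{x_i\}$, then $\neg\Lambda_{\xi_i}(\mathrm{ev}(f,x_i))$".

Let $T$ be the extension of $T_0$ by the definitions
$$B_{\bar u}(\bar x)\ \leftrightarrow\bigwedge_{\bar\xi\in u_1\times\dots\times u_n}\neg\theta_{\bar\xi}(\bar x)\qquad(n\ge1,\ \bar u\in I^n).$$
These are first-order because the $u_j$ are finite.

**Lemma 3.2.** A model $N$ of $T+\Omega$ is covered if and only if it has no total admissible function.

*Proof.* Let $s$ be total and admissible, and put $G(x)=\{s(x)\}$. If $G(x_j)\subseteq u_j$ for all $j$, then $\bar\xi=(s(x_1),\dots,s(x_n))$ shows that $B_{\bar u}(\bar x)$ is false. So $G$ lies in no box.

Conversely, suppose $G:N\to I$ lies in no box. For any $x_1,\dots,x_n\in N$, the pair $(\bar x,(G(x_1),\dots,G(x_n)))$ is then not a box. So there is an admissible function on $\{x_1,\dots,x_n\}$ that sends each $x_j$ into $G(x_j)$.

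For finite $X\subseteq N$, let $D_X$ be the set of $s\in\prod_{x\in N}G(x)$ such that $s{\restriction}X$ is admissible. The sets $D_X$ are nonempty and closed in this compact product of finite spaces, and $D_{X\cup Y}\subseteq D_X\cap D_Y$. So they have a common point, which is a total admissible function. ∎

*Proof of Theorem C.* Skolemize $T$, using dummy arguments to avoid constants. This gives a universal theory $T'$ of size $\lambda$, in a vocabulary $\tau$ of size $\lambda$. Every nonempty model of $T'$ satisfies $T$, and every model of $T$ expands to a model of $T'$.

The models of $T'+\Omega$ form a $\lambda$-universal class $\mathbf C$. By Lemmas 3.1 and 3.2, its covered members are exactly the nonempty full ones with $|A|<\mathsf m(\lambda)$. Their sizes are exactly the cardinals $2^\kappa$ with $\kappa\in S_\lambda(\varphi)$ and $\kappa<\mathsf m(\lambda)$. Apply Proposition 2.1. ∎

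## 4. Transferring failures of amalgamation

We use the following published result.

**Łoś's theorem for AECs** (Boney [5, Theorem 4.3]; see also [1, Section 2]). Let $\kappa>\mathrm{LS}(\mathbf K)$ be measurable, and let $U$ be a $\kappa$-complete ultrafilter on any set. Then $U$-ultraproducts of members of $\mathbf K$ belong to $\mathbf K$, $U$-ultraproducts of $\mathbf K$-embeddings are $\mathbf K$-embeddings, and the diagonal map from a model into its $U$-ultrapower is a $\mathbf K$-embedding.

In this section $\mathbf K$ is any AEC with $\mathrm{LS}(\mathbf K)\le\lambda$. A *span* is a triple $S=(M_0,M_1,M_2)$ with $M_0\prec M_1,M_2$ and $M_1\cap M_2=M_0$. Write $S\le S'$ if $M_i\prec M_i'$ for $i=0,1,2$. If $S\le S'$ and $S'$ can be amalgamated, then so can $S$. The union of a $\le$-chain of spans is a span above every member of the chain.

Let $X\subseteq M_1\cup M_2$. Say that a span $S'\le S$ *contains* $X$ if $X\cap M_i\subseteq M'_i$ for each $i$. There is always such an $S'$ whose models have size at most $|X|+\lambda$. To find it, put $X_0=X$, choose $M_i^n\prec M_i$ of size at most $|X|+\lambda$ containing $X_n\cap M_i$, and put $X_{n+1}=\bigcup_iM_i^n$. By the coherence and chain axioms, the models $M'_i=\bigcup_nM_i^n$ form the required span.

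**Lemma 4.1.** If $\kappa>\lambda$ is measurable and $\mathbf K$ fails AP in some $\mu\ge\kappa$, then it fails AP in every $\nu\ge\mu$.

*Proof.* Let $S^0$ be a span of models of size $\mu$ that cannot be amalgamated. Let $U$ be a nonprincipal $\kappa$-complete ultrafilter on $\kappa$. Build a continuous $\le$-chain $(S^\alpha)_{\alpha\le\nu}$ in which $S^{\alpha+1}$ is the $U$-ultrapower of $S^\alpha$, with $S^\alpha$ identified with its diagonal image.

An injection $\kappa\to M_0^\alpha$ represents a new element of $M_0^{\alpha+1}$. Hence $|M_0^\nu|\ge\nu$.

Let $X$ consist of $M_1^0\cup M_2^0$ together with $\nu$ elements of $M_0^\nu$. Take $S'\le S^\nu$ containing $X$, with all three models of size $\nu$. By coherence, $S^0\le S'$. So $S'$ cannot be amalgamated. ∎

The next lemma is the argument of Baldwin and Boney [1, Section 2], in the form we need.

**Lemma 4.2.** If $\kappa>\lambda$ is strongly compact and $\mathbf K$ fails AP in some $\nu\ge\kappa$, then there is $\rho<\kappa$ such that $\mathbf K$ fails AP in every cardinal in $[\rho,\nu]$.

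*Proof.* Let $S$ be a span of models of size $\nu$ that cannot be amalgamated. We claim that there is $X\in[M_1\cup M_2]^{<\kappa}$ such that no $S'\le S$ containing $X$ can be amalgamated.

Suppose not. For each such $X$, choose $S^X\le S$ containing $X$, together with an amalgam of it. Let $U$ be a fine $\kappa$-complete ultrafilter on $[M_1\cup M_2]^{<\kappa}$. The span $S^*=\prod_XS^X/U$ is amalgamated by the ultraproduct of the chosen amalgams.

Both $S^*$ and the diagonal image of $S$ are $\le$ the ultrapower of $S$. By fineness, the diagonal image lies inside $S^*$, so by coherence it is $\le S^*$. Thus $S$ can be amalgamated, a contradiction.

Take $X$ as in the claim and put $\rho=|X|+\lambda$. Given $\mu\in[\rho,\nu]$, add $\mu$ elements of $M_0$ to $X$, and take $S'\le S$ containing the resulting set, with all three models of size $\mu$. This span cannot be amalgamated. ∎

## 5. Proofs of Theorems A and B

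Fix $\lambda$, and write $\mathsf m=\mathsf m(\lambda)$ and $\mathsf{sc}=\mathsf{sc}(\lambda)$.

### Lower bounds

Let $\varphi_0$ say that $|A|$ is a strong limit cardinal. Let $\varphi_1$ say that $|A|=2^\rho$ for some strong limit cardinal $\rho\ge|\Lambda|$. Both are second-order, because "$|Y|\le|X|$" and "$|Y|=2^{|X|}$" are second-order properties of subsets $X,Y$ of $A$.

By Theorem C, the classes $\mathbf K_{\varphi_0}$ and $\mathbf K_{\varphi_1}$ fail AP exactly on
$$\Gamma_0=\{2^\rho:\lambda\le\rho<\mathsf m,\ \rho\text{ strong limit}\}$$
and
$$\Gamma_1=\{2^{2^\rho}:\lambda\le\rho<\mathsf m,\ \rho\text{ strong limit}\},$$
respectively. Since $\mathsf m$ is inaccessible or $\infty$, both lie below $\mathsf m$ and are unbounded in it. They are disjoint, because $2^\rho<2^{2^\rho}<\rho'$ whenever $\rho<\rho'$ are strong limits.

Let $\mu<\mathsf m$. By disjointness, one of the two classes has AP in $\mu$. If $\mu$ is uncountable, one of them has AP in cofinally many cardinals below $\mu$. Both classes fail AP somewhere above $\mu$. So no $\mu<\mathsf m$ has the defining property of $H(\lambda)$ or of $H'(\lambda)$.

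If $\mathsf m=\infty$, it follows that neither number exists. Moreover, $\mathbf K_{\varphi_0}$ then fails AP on the proper class $\Gamma_0$ and has AP on the proper class $\Gamma_1$. Thus each of (2), (3) and (4) in Theorem A implies (1).

If $\mathsf m<\infty$, we obtain the inequality in Theorem B(1). The class $\mathbf K_{\varphi_0}$ fails AP cofinally below $\mathsf m$ and has AP in all cardinals $\ge\mathsf m$. Together with Lemma 4.1, this proves Theorem B(2). The same class also has AP cofinally below $\mathsf m$, which answers the question from [6] negatively.

### Upper bounds

Suppose $\mathsf m<\infty$. An AEC with $\mathrm{LS}(\mathbf K)\le\lambda$ is determined by its models of size at most $\lambda$ and the strong inclusions between them, since all its models and strong inclusions arise from these by directed unions (see [4]). Up to renaming symbols, there are therefore at most $2^{2^\lambda}$ such classes.

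For each such $\mathbf K$ that fails AP in some cardinal $\ge\mathsf m$, let $\mu_{\mathbf K}$ be the least such cardinal. By Lemma 4.1, $\mathbf K$ fails AP in every cardinal $\ge\mu_{\mathbf K}$. All the remaining classes have AP in every cardinal $\ge\mathsf m$. This proves (4) of Theorem A.

Let $\mu^*$ be the supremum of $\mathsf m$ and all the $\mu_{\mathbf K}$. A class with AP in some cardinal $\ge\mu^*$ has AP in all cardinals $\ge\mathsf m$. Hence $H(\lambda)$ and $H'(\lambda)$ exist, and
$$H(\lambda)\le\mu^*,\qquad H'(\lambda)\le(\mu^*)^{+\omega}.$$
This completes the proof of Theorem A.

It remains to prove Theorem B(3). If $\mathsf{sc}=\infty$, there is nothing more to show.

Suppose $\mathsf m<\mathsf{sc}<\infty$. By Lemma 4.2, each $\mu_{\mathbf K}$ is below $\mathsf{sc}$. Since $\mathsf{sc}$ is inaccessible and exceeds $2^{2^\lambda}$, we get $(\mu^*)^{+\omega}<\mathsf{sc}$. So both Hanf numbers are below $\mathsf{sc}$.

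Suppose $\mathsf m=\mathsf{sc}$. By Lemma 4.2, a class that fails AP in some cardinal $\ge\mathsf m$ fails it in $\mathsf m$ and in all sufficiently large cardinals below $\mathsf m$. So $H(\lambda)$ and $H'(\lambda)$ are at most $\mathsf m$, and Theorem B(1) gives equality. ∎

## 6. Remarks

Theorems A and B also hold with DAP in place of AP. The classes $\mathbf K_\varphi$ have DAP exactly where they have AP, and Section 4 applies unchanged because disjointness of amalgams is preserved by restriction and by ultraproducts.

The proofs also show that both theorems remain true if one considers only $\lambda$-universal classes with joint embedding and no maximal models.

Two finer questions are not settled here. The first is whether $H(\lambda)>\mathsf m(\lambda)$ is consistent. The second is whether Theorem C has an analogue for complete $L_{\omega_1,\omega}$-sentences ordered by elementary substructure in a fragment; our sentences are incomplete and are ordered by substructure.

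## References

1. J. T. Baldwin and W. Boney, *Hanf numbers and presentation theorems in AECs*, in Beyond First Order Model Theory, CRC Press, 2017. arXiv:1511.02935.
2. J. T. Baldwin, A. Kolesnikov and S. Shelah, *The amalgamation spectrum*, J. Symbolic Logic 74 (2009).
3. J. T. Baldwin and S. Shelah, *Hanf numbers for extendibility and related phenomena*. arXiv:2111.01704.
4. J. T. Baldwin, *Categoricity*, University Lecture Series 50, American Mathematical Society, 2009.
5. W. Boney, *Tameness from large cardinal axioms*, J. Symbolic Logic 79 (2014). arXiv:1303.0550.
6. W. Boney and I. Souldatos, *A lower bound for the Hanf number for joint embedding*. arXiv:1808.03017.
7. L. Galeotti, Y. Khomskii and J. Väänänen, *Bounded symbiosis and upwards reflection*. arXiv:2007.14718.
8. R. Grossberg, *Classification theory for abstract elementary classes*, in Logic and Algebra, Contemp. Math. 302 (2002), 165–204.
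9. A. Kolesnikov and C. Lambie-Hanson, *The Hanf number for amalgamation of coloring classes*, J. Symbolic Logic 81 (2016). arXiv:1409.2508.
10. M. Magidor, *How large is the first strongly compact cardinal? or A study on identity crises*, Ann. Math. Logic 10 (1976), 33–57.
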